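\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\epsilon}
\newcommand{\Fol}{\text{\rm F\o l}}

\begin{document}

\title[Isoperimetry on graphs of polynomial growth]{Exact isoperimetric asymptotics on transitive graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a vertex-transitive graph of polynomial growth of degree $Q\geq2$. The smallest edge or vertex boundary of a set of $n$ vertices is known to be of order $n^{1-1/Q}$. We show that it equals $\kappa n^{1-1/Q}(1+O(n^{-\alpha}))$ for some $\alpha>0$, where $\kappa$ is the isoperimetric constant of a polyhedral perimeter on a Carnot group. The F\o lner function therefore has exact asymptotics. Optimal sets, translated and rescaled, converge along subsequences to solutions of the continuum problem. We also show that, in a nilpotent group which is not virtually abelian, word balls are never asymptotically optimal for the vertex boundary.
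\end{abstract}

\maketitle

\section{Introduction}

The isoperimetric profile $I(n)$ of an infinite graph is the smallest boundary that a set of $n$ vertices can have. It controls Sobolev inequalities and the decay of random walks, and on a Cayley graph it determines the F\o lner function. Its order of magnitude is known for many graphs, but its leading constant for few.

Transitive graphs of polynomial growth are a natural class in which to ask for more. By theorems of Gromov \cite{Gr} and Trofimov \cite{Tr}, they are governed by nilpotent groups, and their balls have volume of order $r^Q$ for an integer $Q$ \cite{Ba,Gu}. For volume, the leading constant is understood. Pansu \cite{Pa83} proved that in a nilpotent group the volume divided by $r^Q$ converges, and that rescaled balls converge to a ball in a Carnot group (see also \cite{Br,BL}). For isoperimetry, the general result has been the two-sided bound $I(n)\asymp n^{1-1/Q}$, which goes back to Varopoulos (cf. \cite{CS}).

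We study the two questions which this comparison raises. Does $I(n)/n^{1-1/Q}$ converge? Do the optimal sets have a limit shape?

On the first question, we show that the limit exists on every transitive graph of polynomial growth with $Q\geq2$, for edge and vertex boundaries, with a polynomial rate of convergence (Theorem \ref{thm:asym}). The limit is the value of an isoperimetric problem on Pansu's Carnot group, for a norm computed from the graph by a finite linear program.

On the second, we show that almost optimal sets are relatively compact after translation and rescaling, and that their cluster points solve this continuum problem (Theorem \ref{thm:shape}). In $\Z^d$, the limit shape for the vertex boundary is that of the word balls. This fails in every nilpotent group which is not virtually abelian, whatever the generating set (Theorem \ref{thm:balls}).

Earlier answers concern the commutative case. For Cayley graphs of $\Z^d$, the constant was found by Ruzsa \cite{Ru} for the vertex boundary, and by Barber and Erde \cite{BE} for the edge boundary. Barber, Erde, Keevash and Roberts \cite{BEKR} proved stability of the optimal shapes. Pansu \cite{Pa99} treated periodic Riemannian metrics on $\R^d$. For continuum limits of $\Z^d$-periodic discrete perimeters, see \cite{CGL,BP,CK}; our cell formula is modelled on that of Chambolle and Kreutz \cite{CK}. We know of no earlier proof that the limit exists for a nilpotent group which is not virtually abelian, even for the discrete Heisenberg group with its standard generators. On the continuum side, existence of isoperimetric sets is due to Leonardi and Rigot \cite{LR} and, for general norms, to Pozuelo \cite{Po}. That Carnot--Carath\'eodory balls are not isoperimetric was shown for Heisenberg groups by Monti \cite{Mo00} and by Leonardi and Masnou \cite{LM}.

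The plan of the proof comes from the work of Davis and Sethuraman \cite{DS} on modularity clustering, which builds on Garc\'{\i}a Trillos and Slep\v{c}ev \cite{GS}. There, a combinatorial objective is rewritten in terms of a graph total variation and a volume condition, and a transport map places the discrete sets in one function space. Gamma convergence and compactness then identify the limits of optimizers as solutions of a perimeter problem with prescribed volumes. We carry this out with the random geometric graph replaced by a transitive graph, and Euclidean scaling by the dilations of a nilpotent Lie algebra.

Several features are different here. The group law changes with the scale. Left convolution respects the energy but is not uniformly close to the identity, while right convolution has the opposite properties, so both are needed. The space is not compact, and loss of mass must be excluded, in the spirit of Lions \cite{Li}. Finally, the volume constraint is exact, and we keep all errors polynomial in order to obtain a rate.

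Section \ref{sec:model} describes the two optimization problems and states the results. Section \ref{sec:prelim} collects preliminaries, and Section \ref{sec:reform} rewrites the boundary as a graph total variation. Gamma convergence is proved in Section \ref{sec:gamma}, and the main theorems in Sections \ref{sec:proofs} and \ref{sec:balls}. Two technical lemmas are proved in Section \ref{sec:app}.

\section{Model and Results}\label{sec:model}

\subsection{Isoperimetry on graphs}\label{sub:graphs}

Let $X$ be an infinite, connected, locally finite graph, with graph distance $d$ and closed balls $B(x,r)$. The \emph{edge boundary} of a finite set $A\subset X$ is the set of edges with exactly one endpoint in $A$. Its \emph{vertex boundary} is the set of vertices outside $A$ with a neighbor in $A$. Fix one of the two notions, and let $E(A)$ be the cardinality of the boundary. The \emph{profile} and the \emph{F\o lner function} are
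\[
I(n)=\min\{E(A):\#A=n\},\qquad \Fol(r)=\min\{n\geq1: I(n)\leq n/r\}.
\]
We make the following standing assumption.
\begin{itemize}
\item[(P)] There are a group $G$ of automorphisms of $X$ and a normal subgroup $K$ of $G$, with finite orbits, such that $\Gamma=G/K$ is finitely generated, torsion-free and nilpotent. Moreover, $\Gamma$ acts on the set of $K$-orbits freely and with finitely many orbits.
\end{itemize}

\emph{Every vertex-transitive graph of polynomial growth satisfies (P).} Indeed, by Trofimov's theorem \cite{Tr}, such a graph has an $\mathrm{Aut}(X)$-invariant partition into finite blocks, such that the group induced on the blocks is finitely generated and virtually nilpotent, with finite stabilizers. Let $K$ be the kernel of this action, let $\Gamma$ be a torsion-free nilpotent subgroup of finite index in $\mathrm{Aut}(X)/K$, and let $G$ be its preimage. Then $\Gamma$ acts freely on the blocks with finitely many orbits, and each block is a finite union of $K$-orbits.

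Choose $K$-orbits $O_1,\ldots,O_k$, one from each $\Gamma$-orbit. Let $D=\bigcup_iO_i$ and $m=\#D$, and fix $o\in D$. Each vertex $x$ lies in exactly one set $\gamma O_i$, and we write $p(x)=\gamma$ and $i(x)=i$. The map $p:X\to\Gamma$ is a quasi-isometry whose fibers $\gamma D$ have $m$ elements.

\subsection{The continuum problem}\label{sub:cont}

By Malcev's theorem, $\Gamma$ is a cocompact lattice in a simply connected nilpotent Lie group. We identify this group with its Lie algebra $\n$ by the exponential map, and write $*$ for its product. Let $\n=\n_1\supset\n_2\supset\cdots\supset\n_{\ell+1}=0$ be the lower central series, with $\n_\ell\neq0$, and choose subspaces $V_j$ with $\n_j=V_j\oplus\n_{j+1}$. For $g=\sum_jg_j$ with $g_j\in V_j$, put $\delta_tg=\sum_jt^jg_j$, and let
\[
g*_\e h=\delta_\e(\delta_{1/\e}g*\delta_{1/\e}h),\qquad g*_0h=\lim_{\e\downarrow0}g*_\e h .
\]
Then $(\n,*_0)$ is a Carnot group, of homogeneous dimension $Q=\sum_jj\dim V_j$. By \cite{Ba,Gu}, $\#B(x,r)\asymp r^Q$ for $r\geq1$. We assume $Q\geq2$ throughout, and set $\beta=1-1/Q$. Lebesgue measure $|\cdot|$ on $\n$ is normalized so that $\Gamma$ has covolume $m$.

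For $u:X\to\R$, define the local energy
\begin{equation}\label{eq:ex}
e_x(u)=\frac12\sum_{y\sim x}|u(y)-u(x)|\qquad\text{or}\qquad e_x(u)=\max_{y\sim x}\,(u(y)-u(x))_+ ,
\end{equation}
in the edge case and the vertex case respectively. A form $\xi\in V_1^*$ defines a homomorphism $\xi(g)=\xi(g_1)$ from $(\n,*)$ to $\R$. For $c\in\R^k$, let $u_{\xi,c}(x)=\xi(p(x))+c_{i(x)}$, and put
\begin{equation}\label{eq:cell}
\Psi(\xi,c)=\frac1m\sum_{x\in D}e_x(u_{\xi,c}),\qquad \psi(\xi)=\min_{c\in\R^k}\Psi(\xi,c).
\end{equation}
We check in Lemma \ref{lem:psi} that $\psi$ is a polyhedral norm. Let $\psi^*$ be the dual norm on $V_1$.

The horizontal gradient $\nabla f(g)\in V_1^*$ is given by $\nabla f(g)(v)=\frac{d}{dt}f(g*_0tv)|_{t=0}$. For a field $\Phi=\sum_a\Phi_av_a$, written in a basis of $V_1$, let $\operatorname{div}\Phi=\sum_a\nabla\Phi_a(v_a)$. The total variation and the perimeter are
\[
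TV(f)=\sup\Big\{\int f\operatorname{div}\Phi:\ \Phi\in C_c^\infty(\n;V_1),\ \psi^*(\Phi)\leq1\Big\},\qquad P(F)=TV(\one_F).
\]
The continuum problem is
\begin{equation}\label{eq:cont}
\text{minimize }P(F)\quad\text{subject to }|F|=1 .
\end{equation}
We denote its infimum by $\kappa$.

To compare the two problems, fix a bounded Borel set $T$ with $\n=\bigsqcup_\gamma\gamma*T$. Split each cell $\gamma*T$ into $m$ Borel sets of measure one, labelled by the vertices of $\gamma D$, and let $\tau(g)$ be the label of the set containing $g$. The transport map $\tau:\n\to X$ sends Lebesgue measure to counting measure. For finite $A\subset X$ and $0<\e\leq1$, define
\[
A^\e=\delta_\e(\tau^{-1}A),\qquad E_\e(A)=\e^{Q-1}E(A).
\]
Note that $|A^\e|=\e^Q\#A$.

\subsection{Results}

The first two theorems hold for both notions of boundary, each with its own norm $\psi$.

\begin{theorem}[Asymptotics]\label{thm:asym}
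Let $X$ be a vertex-transitive graph of polynomial growth, or any graph satisfying (P), with $Q\geq2$. Then $0<\kappa<\infty$, and there is $\alpha\in(0,1)$ such that
\[
I(n)=\kappa\,n^{1-1/Q}\big(1+O(n^{-\alpha})\big)\qquad\text{as }n\to\infty .
\]
\end{theorem}

\begin{corollary}
In the same setting, $\Fol(r)=(\kappa r)^Q(1+O(r^{-\alpha}))$ as $r\to\infty$.
\end{corollary}

\begin{proof}
Since $I\geq1$, only integers $n\geq r$ can satisfy $I(n)\leq n/r$. For such $n$, this inequality reads $\kappa r\leq n^{1/Q}(1+O(r^{-\alpha}))$.
\end{proof}

\begin{theorem}[Optimal Sets]\label{thm:shape}
In the setting of Theorem \ref{thm:asym}, let $A_n$ be finite sets with $\#A_n\to\infty$ and $E(A_n)/I(\#A_n)\to1$. Put $\e_n=(\#A_n)^{-1/Q}$. Then there are $\sigma_n\in G$ such that every subsequence has a further subsequence along which
\[
|(\sigma_nA_n)^{\e_n}\,\triangle\,F|\to0
\]
for some solution $F$ of \eqref{eq:cont}.
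\end{theorem}

\begin{theorem}[Balls]\label{thm:balls}
Let $X$ be the Cayley graph of a nilpotent group $\Lambda$, with respect to a finite symmetric generating set $S$, and consider the vertex boundary. If $\Lambda$ is not virtually abelian, then
\[
\liminf_{r\to\infty}\frac{E(B(o,r))}{I(\#B(o,r))}>1 .
\]
\end{theorem}

\subsection{Discussion}\label{sub:disc}
\mbox{}

{\bf 1.} For the Cayley graph of a nilpotent group $\Lambda$, take $G=\Lambda$, and let $K=D$ be its torsion subgroup, which is finite. Then $k=1$, and
\[
\psi(\xi)=\frac12\sum_{s\in S}|\xi(p(s))|\qquad\text{or}\qquad\psi(\xi)=\max_{s\in S}\xi(p(s)).
\]
For $\Lambda=\Z^d$, the solutions of \eqref{eq:cont} are the corresponding Wulff shapes, a zonotope and the convex hull of $S$, as in \cite{BE,Ru}.

{\bf 2.} We do not evaluate $\kappa$ when $\ell\geq2$, and we do not claim that the solution of \eqref{eq:cont} is unique up to translation. For the Heisenberg group, these are the crystalline versions of Pansu's isoperimetric problem, studied in \cite{FMRS,PR}. The exponent $\alpha$ has not been optimized.

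{\bf 3.} The assumption $Q\geq2$ is needed. On the ladder $\Z\times K_2$, which is $3$-regular, the edge profile is bounded and has the parity of $n$, so it does not converge.

\section{Preliminaries}\label{sec:prelim}

Constants $C,c>0$ depend only on $X$ and on the choices made above, and may change from line to line. The parameter $\eta$ lies in $(0,\eta_0]$, where $\eta_0\leq1/2$ is a small constant, so bounded factors can be absorbed in $\eta^{-C}$.

\subsection{Rescaled group laws}

Fix Euclidean norms on the $V_j$. Let $\|g\|=\max_j|g_j|^{1/j}$ and $W(r)=\{g:\|g\|\leq r\}$. The set $W(r)$ is convex and has measure $Cr^Q$.

By the Baker--Campbell--Hausdorff formula, $g*_\e h$ is a polynomial in $(g,h,\e)$. For each $\e\in[0,1]$, the inverse of $g$ is $-g$, and Lebesgue measure is bi-invariant. The identity $\delta_t(g*_\e h)=\delta_tg*_{t\e}\delta_th$ gives
\begin{equation}\label{eq:tri}
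\|g*_\e h\|\leq C(\|g\|+\|h\|+\e).
\end{equation}
Since $g*_\e0=g$ and $\delta_\e s=\e s_1+O(\e^2)$, we also have, for $s$ in a fixed bounded set,
\begin{equation}\label{eq:taylor}
g*_\e\delta_\e s=g+\e\,\tfrac{d}{dt}(g*_0ts_1)\big|_{t=0}+O\big(\e^2(2+\|g\|)^C\big).
\end{equation}
In particular, a cell $\delta_\e(\gamma*T)$ which meets $W(\eta^{-2})$ lies within Euclidean distance $\e\eta^{-C}$ of $\delta_\e\gamma$.

By Guivarc'h \cite{Gu}, the word length of $\gamma\in\Gamma$ is comparable to $\|\gamma\|$, up to additive and multiplicative constants. Hence
\begin{equation}\label{eq:box}
c\|g\|-C\leq d(o,\tau(g))\leq C\|g\|+C .
\end{equation}
We may therefore fix $c_0\in(0,1/4]$ such that, for $\e\leq\eta\leq\eta_0$, the integer $R=\lfloor c_0/(\eta\e)\rfloor$ is at least $2$ and satisfies
\begin{equation}\label{eq:R}
W(c/\eta)\subset B(o,R)^\e,\qquad \{x:d(x,D)\leq4R\}^\e\subset W(1/\eta).
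\end{equation}

\begin{lemma}\label{lem:transl}
For finite $A\subset X$ and $h\in\n$,
\[
\|\one_{A^\e}(\cdot*_\e h)-\one_{A^\e}\|_{L^1}\leq C(\e+\|h\|)E_\e(A).
\]
\end{lemma}

\begin{proof}
By scaling, take $\e=1$. Write $h=\gamma*t$ with $t\in T$. This shows that $h$ is a product of at most $C(1+\|h\|)$ elements of a fixed compact set. By right invariance and the triangle inequality, it suffices to treat $h$ in that set. Then $d(\tau(g),\tau(g*h))\leq C$ for all $g$. So, if exactly one of these two vertices is in $A$, then $\tau(g)$ is within distance $C$ of the boundary of $A$. There are at most $CE(A)$ such vertices.
\end{proof}

\subsection{Perimeter}

We use the following standard facts about the Carnot group $(\n,*_0)$. See \cite{FSS,GN} for Euclidean $\psi$. The proofs of (T1) and (T2) do not depend on the norm, and (T3) follows from the Euclidean case by equivalence of norms.
\begin{itemize}
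\item[(T1)] $TV$ is convex, invariant under left translations, and lower semicontinuous in $L^1$. Also, $P(\delta_tF)=t^{Q-1}P(F)$.
\item[(T2)] Let $f\geq0$ be smooth, or Lipschitz for a Carnot--Carath\'eodory distance. Then $TV(f)=\int\psi(\nabla f)=\int_0^\infty P(\{f>t\})\,dt$.
\item[(T3)] We have $0<\kappa<\infty$. If $|F|<\infty$, then $P(F)\geq\kappa|F|^\beta$ and $\|\one_F(\cdot*_0h)-\one_F\|_{L^1}\leq C\|h\|P(F)$.
\end{itemize}
Since $|U\cap\{f>t\}|\leq|U|^{1/Q}|\{f>t\}|^\beta$, it follows that
\begin{equation}\label{eq:sob}
\kappa\int_Uf\leq|U|^{1/Q}\,TV(f)\qquad\text{for }0\leq f\in C_c^\infty(\n)\text{ and Borel }U .
\end{equation}

\subsection{Mollifiers and partitions}

Fix a smooth probability density $\phi$ supported in $W(1)$, and let $\phi_\zeta=\zeta^{-Q}\phi\circ\delta_{1/\zeta}$. For $\e\in[0,1]$ and $\zeta=\eta^{b_0}$, where $b_0$ is the constant of the next lemma, define the left convolution
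\[
L_\e w(g)=\int\phi_\zeta(g*_\e h^{-1})\,w(h)\,dh=\int\phi_\zeta(h)\,w(h^{-1}*_\e g)\,dh .
\]
By \eqref{eq:tri}, the kernel $\phi_\zeta(g*_\e h^{-1})$ vanishes unless $1+\|g\|\asymp1+\|h\|$. Since the product is polynomial, we obtain:
\begin{itemize}
\item[(L)] If $g$ or $h$ lies in $W(\eta^{-2})$, then the kernel and its Euclidean derivatives in $(g,h)$ of order at most two are bounded by $\eta^{-C}$.
\end{itemize}

The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:moll}
There is a constant $b_0\geq1$ with the following property. Let $\e\in[0,1]$ and $w\in L^1$, and suppose that $\|w(\cdot*_\e h)-w\|_{L^1}\leq M$ whenever $\|h\|\leq\eta$. Then
\[
\int_{W(\eta^{-2})}|L_\e w-w|\leq2M+\eta\|w\|_{L^1}.
\]
\end{lemma}

\begin{lemma}\label{lem:part}
Let $A\subset X$ be finite and let $R\geq2$ be an integer. Then $A$ can be partitioned into sets $A_1,A_2,\ldots$ of diameter at most $4R$, with $A\cap B(o,R)\subset A_1\subset B(o,2R)$, such that
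\[
\sum_jE(A_j)\leq E(A)+C\,\#A/R .
\]
\end{lemma}

\section{Reformulation of the boundary functional}\label{sec:reform}

Define the \emph{graph total variation} $GTV(u)=\sum_{x\in X}e_x(u)$. In both cases of \eqref{eq:ex}, the functional $e_x$ is convex, positively homogeneous, Lipschitz, and unchanged by adding a constant. It satisfies $e_x(u\circ\sigma)=e_{\sigma x}(u)$ for every automorphism $\sigma$. Directly from the definitions,
\begin{equation}\label{eq:coarea}
E(A)=GTV(\one_A),\qquad GTV(u)=\int_\R GTV(\one_{\{u>t\}})\,dt .
\end{equation}
Thus $I(n)$ is the minimum of $GTV$ over indicator functions of total mass $n$.

We will need to average over $K$. For finite $A$, let $\bar u$ be the function equal to $u_i(\gamma):=\#(A\cap\gamma O_i)/\#O_i$ on $\gamma O_i$. The group $K$ acts on the finite set $KA$ through a finite group, and $\bar u$ is the average of the translates of $\one_A$ under this group. By convexity,
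\begin{equation}\label{eq:avg}
GTV(\bar u)\leq E(A).
\end{equation}

\begin{lemma}\label{lem:psi}
The minimum in \eqref{eq:cell} is attained, and $\psi$ is a polyhedral norm. There is a Lipschitz map $c:V_1^*\to\R^k$ with $c(0)=0$ and $\Psi(\xi,c(\xi))=\psi(\xi)$ for all $\xi$.
\end{lemma}

\begin{proof}
The function $\Psi$ is nonnegative and is a maximum of finitely many linear forms in $(\xi,c)$. By linear programming, the minimum is attained, and $\psi$ is a maximum of finitely many linear forms.

Let $u=u_{\xi,c}$. If $\sigma\in G$ has image $\gamma\in\Gamma$, then $u\circ\sigma=u+\xi(\gamma)$. So, if $\Psi(\xi,c)=0$, then $e_x(u)=0$ for every $x\in X$, and $u$ is constant. This forces $\xi$ to vanish on the lattice $\Gamma$, so that $\xi=0$.

Symmetry is clear in the edge case. In the vertex case, let $\tilde u(x)=-\max_{B(x,1)}u$. The function $\tilde u+\xi\circ p$ is $G$-invariant, so $\tilde u=u_{-\xi,c'}$ for some $c'$. As $\tilde u\leq-u(x)$ on $B(x,1)$, we have $e_x(\tilde u)\leq-u(x)-\tilde u(x)=e_x(u)$. Hence $\psi(-\xi)\leq\psi(\xi)$ for every $\xi$, and equality follows.

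Finally, triangulate the boundary of the polytope $\{\psi\leq1\}$. Choose a minimizer $c(\xi)$ at each vertex, and extend linearly to the cone over each simplex. On such a cone $\psi$ is linear, so convexity of $\Psi$ gives $\Psi(\xi,c(\xi))\leq\psi(\xi)$.
\end{proof}

\section{Gamma convergence}\label{sec:gamma}

We show that $E_\e$ Gamma-converges to $P$ in $L^1$, with polynomial error bounds. Below, $b\geq1$ is one constant, large enough for both Lemma \ref{lem:smooth} and Lemma \ref{lem:recov}.

\subsection{Liminf Inequality and Compactness}

The main estimate replaces a discrete set by a smooth function at almost no cost.

\begin{lemma}\label{lem:smooth}
Let $\e\leq\eta^b$, let $A$ be finite with $A^\e\subset W(1/\eta)$, and put $M=|A^\e|+E_\e(A)$. Then $f=L_\e\one_{A^\e}$ is supported in $W(\eta^{-2})$, has $\|f\|_{C^1}\leq\eta^{-C}M$, and satisfies
\[
\|f-\one_{A^\e}\|_{L^1}\leq C\eta M,\qquad TV(f)\leq E_\e(A)+\eta M .
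\]
\end{lemma}

\begin{proof}
By \eqref{eq:tri}, $f$ is supported in $W(C/\eta)\subset W(\eta^{-2})$. The $C^1$ bound follows from (L), and the $L^1$ bound from Lemmas \ref{lem:transl} and \ref{lem:moll}. It remains to estimate $TV(f)$. With $u_i$ and $\bar u$ as in Section \ref{sec:reform}, define
\[
\lambda_\gamma(g)=m\e^Q\phi_\zeta\big(g*_\e(\delta_\e\gamma)^{-1}\big),\qquad f_i(g)=\sum_{\gamma\in\Gamma}\lambda_\gamma(g)\,u_i(\gamma).
\]

{\it Step 1.} We claim that
\begin{equation}\label{eq:fi}
\|f_i\|_{C^2}\leq\eta^{-C}M,\qquad\|f_i-f\|_{C^1}\leq\e\eta^{-C}M .
\end{equation}
The first bound follows from (L). For the second, in the integral defining $f$, replace each $h\in\delta_\e(\gamma*T)$ by $\delta_\e\gamma$. By (L) and the remark after \eqref{eq:taylor}, this changes $f$ by at most $\e\eta^{-C}|A^\e|$ in $C^1$. The result is
\[
\sum_\gamma\lambda_\gamma(g)\,\#(A\cap\gamma D)/m .
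\]
Now $\#(A\cap\gamma D)/m=u_i(\gamma)$ unless $\gamma D$ meets both $A$ and its complement. The sets $\gamma D$ have bounded diameter, so there are at most $CE(A)$ such $\gamma$. They contribute at most $\eta^{-C}\e^QE(A)=\e\eta^{-C}E_\e(A)$, which proves \eqref{eq:fi}.

{\it Step 2.} For $g\in\n$, define a function on $X$ by $U_g(y)=f_{i(y)}(g*_\e\delta_\e p(y))$. Since $\lambda_{\gamma s}(g*_\e\delta_\e s)=\lambda_\gamma(g)$ for $s\in\Gamma$, a change of summation variable gives
\[
U_g=\sum_\gamma\lambda_\gamma(g)\,\bar u\circ\gamma .
\]
Here $\bar u\circ\gamma$ is well defined because $\bar u$ is $K$-invariant. By convexity and homogeneity,
\[
\sum_{y\in D}e_y(U_g)\leq\sum_\gamma\lambda_\gamma(g)\sum_{y\in\gamma D}e_y(\bar u).
\]
As $\int\lambda_\gamma=m\e^Q$, it follows from \eqref{eq:avg} that
\begin{equation}\label{eq:jensen}
\int\frac1m\sum_{y\in D}e_y(U_g)\,dg\leq\e^QGTV(\bar u)\leq\e E_\e(A).
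\end{equation}

{\it Step 3.} Let $g\in W(\eta^{-2})$ and $d(y,D)\leq1$, so that $p(y)$ lies in a fixed finite set. By \eqref{eq:taylor} and \eqref{eq:fi},
\[
U_g(y)=\e\,u_{\xi,c}(y)+O(\e^2\eta^{-C}M),\qquad\text{where }\xi=\nabla f(g),\quad c_i=f_i(g)/\e .
\]
Since $\Psi(\xi,c)\geq\psi(\xi)$ for every $c$, the integrand in \eqref{eq:jensen} is at least $\e\psi(\nabla f(g))-\e^2\eta^{-C}M$. Integrating over $W(\eta^{-2})$, we get $TV(f)\leq E_\e(A)+\e\eta^{-C}M$. This proves the lemma if $b$ is large enough.
\end{proof}

Call a sequence of sets $F_n\subset\n$ \emph{tight} if $\limsup_n|F_n\setminus W(r)|\to0$ as $r\to\infty$.

\begin{proposition}\label{prop:liminf}
Let $\e_n\to0$, and let $A_n\subset X$ be finite.
\begin{enumerate}
\item[(i)] If $\{A_n^{\e_n}\}$ is tight and $|A_n^{\e_n}|+E_{\e_n}(A_n)$ is bounded, then $\{\one_{A_n^{\e_n}}\}$ is relatively compact in $L^1$.
\item[(ii)] If $\one_{A_n^{\e_n}}\to\one_F$ in $L^1$, then $P(F)\leq\liminf_nE_{\e_n}(A_n)$.
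\end{enumerate}
\end{proposition}

\begin{proof}
In (ii), we may pass to a subsequence along which $E_{\e_n}(A_n)$ tends to its liminf, assumed finite. A sequence converging in $L^1$ is tight, so the hypotheses of (i) hold in both parts. Let $M$ bound $|A_n^{\e_n}|+E_{\e_n}(A_n)$.

Fix $\eta$. For large $n$, apply Lemma \ref{lem:part} to $A_n$, with $R$ as in \eqref{eq:R}, and apply Lemma \ref{lem:smooth} to the first piece. This gives functions $f_{n,\eta}$ with
\begin{align*}
\|f_{n,\eta}-\one_{A_n^{\e_n}}\|_{L^1}&\leq C\eta M+|A_n^{\e_n}\setminus W(c/\eta)|,\\
TV(f_{n,\eta})&\leq E_{\e_n}(A_n)+C\eta M .
\end{align*}
For fixed $\eta$, these functions are bounded in $C^1$ and have a common compact support, so they form a relatively compact set in $L^1$. By tightness, $\{\one_{A_n^{\e_n}}\}$ is totally bounded, which gives (i). In (ii), choose $\eta_n\to0$ slowly enough that $f_{n,\eta_n}\to\one_F$ in $L^1$, and use (T1).
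\end{proof}

\subsection{Existence of Recovery Sequence}

\begin{lemma}\label{lem:recov}
Suppose $|F|+P(F)<\infty$. There is a constant $C_F$ with the following property. Let $\e\leq\eta^b$ and $\omega=(\eta+|F\setminus W(1/\eta)|)^{1/2}$. Then some finite $A\subset X$ satisfies
\[
|A^\e\triangle F|\leq C_F\,\omega,\qquad E_\e(A)\leq P(F)+C_F\,\omega .
\]
\end{lemma}

\begin{proof}
We allow $C_F$ to change from line to line. The exponents below do not depend on $F$.

{\it Step 1.} Fix a smooth $\chi:\n\to[0,1]$, equal to $1$ on $W(1)$ and supported in $W(2)$. Let $f=(\chi\circ\delta_\eta)\,L_0\one_F$. By (T1), $TV(L_0\one_F)\leq P(F)$, and by scaling, $\psi(\nabla(\chi\circ\delta_\eta))\leq C\eta$. Together with (T3), Lemma \ref{lem:moll} and (L), this gives
\[
TV(f)\leq P(F)+C_F\eta,\qquad\|f-\one_F\|_{L^1}\leq C_F\omega^2,\qquad\|f\|_{C^2}\leq\eta^{-C}.
\]

{\it Step 2.} With the map $c$ of Lemma \ref{lem:psi}, define the finitely supported function
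\[
u(x)=f(\delta_\e p(x))+\e\,c_{i(x)}\big(\nabla f(\delta_\e p(x))\big).
\]
Only $\gamma$ with $\delta_\e\gamma\in W(C/\eta)$ can have $\sum_{x\in\gamma D}e_x(u)\neq0$, and there are at most $C(\eta\e)^{-Q}$ of these. Fix one, with a lift $\sigma\in G$, and put $g=\delta_\e\gamma$ and $\xi=\nabla f(g)$. By \eqref{eq:taylor} and the Lipschitz property of $c$,
\[
u(\sigma y)=f(g)+\e\,u_{\xi,c(\xi)}(y)+O(\e^2\eta^{-C})\qquad\text{if }d(y,D)\leq1 .
\]
Hence $\sum_{x\in\gamma D}e_x(u)=\e m\,\psi(\nabla f(g))+O(\e^2\eta^{-C})$. The cell $\delta_\e(\gamma*T)$ has measure $m\e^Q$, and on it $f$ and $\nabla f$ differ from their values at $g$ by at most $\e\eta^{-C}$. Summing over $\gamma$,
\[
\e^{Q-1}GTV(u)\leq TV(f)+\e\eta^{-C},\qquad\|u\circ\tau\circ\delta_{1/\e}-f\|_{L^1}\leq\e\eta^{-C}.
\]
If $b$ is large enough, both errors are at most $\eta$.

{\it Step 3.} If $\omega\geq1/4$, take $A=\emptyset$. Otherwise, by \eqref{eq:coarea}, there is $t\in(\omega,1-\omega)$ such that $A=\{u>t\}$ satisfies $E(A)\leq GTV(u)/(1-2\omega)$. This gives the bound on $E_\e(A)$. On $A^\e\triangle F$ we have $|u\circ\tau\circ\delta_{1/\e}-\one_F|\geq\omega$, while the $L^1$ norm of this difference is at most $C_F\omega^2$. So $|A^\e\triangle F|\leq C_F\omega$.
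\end{proof}

Taking $\eta=\e^{1/b}$ gives a recovery sequence for $F$. Together with Proposition \ref{prop:liminf}, this proves the Gamma convergence.

\section{Proofs of Theorems \ref{thm:asym} and \ref{thm:shape}: Asymptotics and optimal sets}\label{sec:proofs}

\subsection{Upper bound}

We first meet the volume constraint exactly.

\begin{lemma}\label{lem:upper}
Let $|F|=1$ and $P(F)<\infty$. Put $\eta_n=n^{-1/(2Qb)}$ and $\omega_n=(\eta_n+|F\setminus W(1/\eta_n)|)^{1/2}$. Then, as $n\to\infty$,
\[
I(n)\leq\big(P(F)+O(\omega_n^\beta)\big)\,n^\beta .
\]
\end{lemma}

\begin{proof}
Note that $\omega_n\to0$. Define $\e$ by $\e^{-Q}(1+C_F\omega_n)=n$. For large $n$ we have $\e\leq\eta_n^b$, and Lemma \ref{lem:recov} gives a set $A$ with
\[
0\leq n-\#A\leq2C_F\omega_nn,\qquad E(A)\leq(P(F)+C_F\omega_n)n^\beta .
\]
Add to $A$ a distant translate of an optimal set with $n-\#A$ vertices. This shows that
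\begin{equation}\label{eq:rec}
I(n)\leq(P(F)+C_F\omega_n)n^\beta+\max_{n'\leq2C_F\omega_nn}I(n'),
\end{equation}
where $I(0)=0$. For large $n$, the maximum involves only $n'\leq n/2$. Since $\beta>0$, induction gives $I(n)=O(n^\beta)$. Inserting this in the right side of \eqref{eq:rec} finishes the proof.
\end{proof}

\subsection{Lower bound and concentration}

A single estimate gives the lower bound and prevents loss of mass.

\begin{lemma}\label{lem:lower}
Let $\e\leq\eta^b$, and suppose $\#A=\e^{-Q}$ and $E_\e(A)\leq2\kappa$. Then $A$ has a subset $A_*$, of diameter at most $1/(\eta\e)$, such that
\[
\kappa-C\eta\leq\Big(\frac{\#A_*}{\#A}\Big)^{1/Q}\big(E_\e(A)+C\eta\big).
\]
\end{lemma}

\begin{proof}
Partition $A$ by Lemma \ref{lem:part}, with $R$ as in \eqref{eq:R}, and let $A_*$ be a largest piece. Write $a_j=\e^Q\#A_j$, $a_*=\max_ja_j$, and $E_j=E_\e(A_j)$. Then
\[
\sum_ja_j=1,\qquad\sum_jE_j\leq E_\e(A)+C\eta .
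\]
Translate each nonempty piece by an element of $G$ so that it meets $D$. This changes neither $a_j$ nor $E_j$. By \eqref{eq:R}, Lemma \ref{lem:smooth} applies to the translated piece and gives a function $f$. Using \eqref{eq:sob} with $U=A_j^\e$,
\[
\kappa\big(a_j-C\eta(a_j+E_j)\big)\leq\kappa\int_{A_j^\e}f\leq a_*^{1/Q}\big(E_j+\eta(a_j+E_j)\big).
\]
Now sum over $j$.
\end{proof}

Apply Lemma \ref{lem:lower} to an optimal set of $n$ vertices, with $\e=n^{-1/Q}$ and $\eta=\e^{1/b}$. Since $\#A_*\leq\#A$, we find for large $n$ that
\begin{equation}\label{eq:lower}
I(n)\geq\big(\kappa-Cn^{-1/(Qb)}\big)n^\beta .
\end{equation}
(If $E_\e(A)>2\kappa$, this is trivial.) Taking the infimum over $F$ in Lemma \ref{lem:upper}, we conclude that
\begin{equation}\label{eq:limit}
I(n)/n^\beta\to\kappa .
\end{equation}

\subsection{Proof of Theorem \ref{thm:shape}}

By \eqref{eq:limit}, $E_{\e_n}(A_n)\to\kappa$. Hence, for each fixed $\eta$ and all large $n$, Lemma \ref{lem:lower} gives a set $A_{n,\eta}\subset A_n$ of diameter at most $1/(\eta\e_n)$, with $\#A_{n,\eta}\geq(1-C_1\eta)\#A_n$. Here $C_1$ does not depend on $\eta$.

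Fix $\eta_1\leq\eta_0$ with $C_1\eta_1<1/2$, and choose $\sigma_n\in G$ so that $\sigma_nA_{n,\eta_1}$ meets $D$. For $\eta\leq\eta_1$ and large $n$, the sets $A_{n,\eta}$ and $A_{n,\eta_1}$ intersect, since each contains more than half of $A_n$. So $\sigma_nA_{n,\eta}$ lies within distance $2/(\eta\e_n)$ of $D$. By \eqref{eq:box},
\begin{equation}\label{eq:tail}
\limsup_{n\to\infty}|(\sigma_nA_n)^{\e_n}\setminus W(r)|\leq C/r\qquad\text{for all }r\geq1 .
\end{equation}
The sequence is therefore tight. By Proposition \ref{prop:liminf}, every subsequence has a further subsequence converging in $L^1$ to some $\one_F$, with $|F|=1$ and $P(F)\leq\kappa$. Such an $F$ solves \eqref{eq:cont}. \qed

\subsection{Proof of Theorem \ref{thm:asym}}

Apply Theorem \ref{thm:shape} to a sequence of optimal sets. It yields a solution $F$ of \eqref{eq:cont}, and \eqref{eq:tail} shows that $|F\setminus W(r)|\leq C/r$ for $r\geq1$. For this $F$, we have $\omega_n\leq Cn^{-1/(4Qb)}$ in Lemma \ref{lem:upper}. Together with \eqref{eq:lower}, this proves the theorem with $\alpha=\beta/(4Qb)$. \qed

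\section{Proof of Theorem \ref{thm:balls}: Balls are not optimal}\label{sec:balls}

Let $\rho(g)$ be the Carnot--Carath\'eodory distance from $0$ to $g$ in $(\n,*_0)$, where horizontal velocities are measured by $\psi^*$. This distance is left-invariant and geodesic. It satisfies $\rho(\delta_tg)=t\rho(g)$ and $\rho(g)\geq\psi^*(g_1)$, with equality for $g\in V_1$. Let $\mathcal B=\{\rho<1\}$. By scaling, the level sets of $\rho$ are null.

We use Pansu's differentiability theorem \cite{Pa89}: if $f$ is Lipschitz for this distance, then for almost every $g$,
\begin{equation}\label{eq:diff}
f(g*_0h)=f(g)+\nabla f(g)(h_1)+o(\rho(h))\qquad\text{as }h\to0 .
\end{equation}
The next statement holds for every Carnot group and every norm. Its proof starts from Monti's observation \cite{Mo03} that optimality of balls is tied to a Brunn--Minkowski inequality.

\begin{proposition}\label{prop:ball}
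If $\ell\geq2$, then $P(\mathcal B)>\kappa|\mathcal B|^\beta$.
\end{proposition}

\begin{proof}
{\it Step 1.} If $f$ is $1$-Lipschitz, then $\psi(\nabla f)\leq1$ almost everywhere. For $f=\rho$, equality holds, as one sees from \eqref{eq:diff} by moving from $g$ along a geodesic towards $0$. Applying (T2) to $(1-\rho)_+$ gives $\int_0^1r^{Q-1}P(\mathcal B)\,dr=|\mathcal B|$, that is, $P(\mathcal B)=Q|\mathcal B|$. So, if the proposition fails, then $\kappa=Q|\mathcal B|^{1/Q}$. Assume this.

{\it Step 2.} Fix $z\in V_\ell\setminus\{0\}$. It is central, and $g*_0tz=g+tz$. Let
\[
\tilde\rho(g)=\min_{0\leq t\leq1}\rho(g-tz),\qquad v(r)=|\{\tilde\rho<r\}| .
\]
The function $\tilde\rho$ is the distance to the segment $[0,z]$. It is $1$-Lipschitz, and $0\leq\rho-\tilde\rho\leq\rho(z)$. Applying (T2) to truncations of $\tilde\rho$, and then (T3), we get for $0<r_1<r_2$ that
\[
v(r_2)-v(r_1)\geq\int_{r_1}^{r_2}P(\{\tilde\rho<r\})\,dr\geq\kappa\int_{r_1}^{r_2}v(r)^\beta\,dr .
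\]
So the nondecreasing function $v^{1/Q}$ has derivative at least $\kappa/Q=|\mathcal B|^{1/Q}$ almost everywhere. Also, $v(1)\geq|\mathcal B\cup(\mathcal B+z)|>|\mathcal B|$, because $\mathcal B$ is bounded and has positive measure. Hence there is $\theta>0$ with $v(r)\geq|\mathcal B|(r+\theta)^Q$ for $r\geq1$. Since $v(r)\geq|\mathcal B|r^Q$ for all $r$, it follows that
\begin{equation}\label{eq:excess}
J(R):=\int_0^R\big(v(r)-|\mathcal B|r^Q\big)\,dr\geq\theta|\mathcal B|(R^Q-1)\qquad\text{for }R\geq1 .
\end{equation}

{\it Step 3.} On the other hand, for $R\geq\rho(z)$,
\begin{align*}
J(R)&=\int\big[(R-\tilde\rho)_+-(R-\rho)_+\big]\leq\int_{\{\rho<2R\}}(\rho-\tilde\rho)\\
&=R^Q\int_{\{\rho<2\}}\ \max_{0\leq t\leq1}R\big[\rho(g)-\rho(g-tR^{-\ell}z)\big]\,dg .
\end{align*}
The increment $h=-tR^{-\ell}z$ has $\rho(h)\leq\rho(z)/R$, and $h_1=0$ because $\ell\geq2$. So the last integrand is bounded by $\rho(z)$ and, by \eqref{eq:diff}, tends to $0$ almost everywhere as $R\to\infty$. Thus $J(R)=o(R^Q)$, contradicting \eqref{eq:excess}.
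\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:balls}.}
We use the choices in item 1 of Subsection \ref{sub:disc}. Since $\Lambda$ is not virtually abelian, $\Gamma$ is not abelian, and $\ell\geq2$. The unit ball of $\psi^*$ is the convex hull of the $V_1$-components of $p(S)$. Pansu's theorem \cite{Pa83} (see also \cite{Br}) states that the word length of $\gamma\in\Gamma$ with respect to $p(S)$, divided by $\rho(\gamma)$, tends to $1$ as $\gamma\to\infty$. As $K$ is finite, it follows that $d(o,x)/\rho(p(x))\to1$ as $x\to\infty$.

By \eqref{eq:taylor}, $\delta_\e p(\tau(\delta_{1/\e}g))\to g$ as $\e\to0$, for each $g$. Hence $\e\,d(o,\tau(\delta_{1/\e}g))\to\rho(g)$. By \eqref{eq:box} and dominated convergence, $|B(o,r)^{1/r}\triangle\mathcal B|\to0$. In particular, $\#B(o,r)\sim|\mathcal B|r^Q$. Proposition \ref{prop:liminf}, Theorem \ref{thm:asym} and Proposition \ref{prop:ball} now give
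\[
\liminf_{r\to\infty}\frac{E(B(o,r))}{I(\#B(o,r))}\geq\frac{P(\mathcal B)}{\kappa|\mathcal B|^\beta}>1 .
\]
This finishes the proof. \qed

\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:moll}}

In this proof, the constants $C$ do not depend on $b_0$. Consider the right convolution at scale $\eta$,
\[
\tilde w(g)=\int\phi_\eta(h)\,w(g*_\e h^{-1})\,dh=\int\phi_\eta(h^{-1}*_\e g)\,w(h)\,dh .
\]
The first expression gives $\|\tilde w-w\|_{L^1}\leq M$. Since $L_\e$ is a contraction on $L^1$, also $\|L_\e\tilde w-L_\e w\|_{L^1}\leq M$.

By the second expression and \eqref{eq:tri}, the Euclidean gradient of $\tilde w$ is at most $\eta^{-C}\|w\|_{L^1}$ on the convex set $W(\eta^{-3})$. Let $g\in W(\eta^{-2})$ and $\|h\|\leq\zeta$. Then $h^{-1}*_\e g$ lies in $W(\eta^{-3})$, within Euclidean distance $\zeta\eta^{-C}$ of $g$. Therefore
\[
\int_{W(\eta^{-2})}|L_\e\tilde w-\tilde w|\leq\zeta\eta^{-C}\|w\|_{L^1}.
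\]
For $\zeta=\eta^{b_0}$ with $b_0$ large, this is at most $\eta\|w\|_{L^1}$. The triangle inequality finishes the proof. \qed

\subsection{Proof of Lemma \ref{lem:part}}

Let $z_1=o,z_2,\ldots$ be a maximal family of vertices at mutual distances greater than $R$. The balls $B(z_j,R)$ cover $X$. Since $\#B(x,r)\asymp r^Q$, each vertex lies in at most $C$ of the balls $B(z_j,2R)$. By averaging, choose $r_j\in\{R+1,\ldots,2R\}$ such that the shell $\Sigma_j=\{x:r_j-1\leq d(z_j,x)\leq r_j\}$ satisfies
\[
\#(A\cap\Sigma_j)\leq\frac2R\,\#\big(A\cap B(z_j,2R)\big).
\]
Then $\sum_j\#(A\cap\Sigma_j)\leq C\#A/R$. Define
\[
A_j=\big(A\cap B(z_j,r_j)\big)\setminus\bigcup_{l<j}B(z_l,r_l).
\]
These sets partition $A$ and satisfy the required diameter bound and inclusions.

If $B(x,1)$ meets at most one piece, then $\sum_je_x(\one_{A_j})=e_x(\one_A)$. Suppose instead that it contains $y\in A_l$ and $y'\in A_j$, with $l<j$. Then $d(z_l,y')>r_l$ and $d(y,y')\leq2$, so $y\in A\cap\Sigma_l$. Hence there are at most $C\#A/R$ such vertices $x$, and for each of them $\sum_je_x(\one_{A_j})\leq C$. Summing over $x$ proves the lemma. \qed

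\begin{thebibliography}{99}

\bibitem{BE} {\sc Barber, B. and Erde, J.} (2018). Isoperimetry in integer lattices. {\em Discrete Analysis}, Paper 7.

\bibitem{BEKR} {\sc Barber, B., Erde, J., Keevash, P. and Roberts, A.} (2023). Isoperimetric stability in lattices. {\em Proc. Amer. Math. Soc.} {\bf 151}.

\bibitem{Ba} {\sc Bass, H.} (1972). The degree of polynomial growth of finitely generated nilpotent groups. {\em Proc. London Math. Soc.} {\bf 25}, 603--614.

\bibitem{BP} {\sc Braides, A. and Piatnitski, A.} (2013). Homogenization of surface and length energies for spin systems. {\em J. Funct. Anal.} {\bf 264}, 1296--1328.

\bibitem{Br} {\sc Breuillard, E.} (2014). Geometry of locally compact groups of polynomial growth and shape of large balls. {\em Groups Geom. Dyn.} {\bf 8}, 669--732.

\bibitem{BL} {\sc Breuillard, E. and Le Donne, E.} (2013). On the rate of convergence to the asymptotic cone for nilpotent groups and subFinsler geometry. {\em PNAS} {\bf 110}, 19220--19226.

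\bibitem{CGL} {\sc Chambolle, A., Giacomini, A. and Lussardi, L.} (2010). Continuous limits of discrete perimeters. {\em ESAIM Math. Model. Numer. Anal.} {\bf 44}, 207--230.

\bibitem{CK} {\sc Chambolle, A. and Kreutz, L.} (2023). Crystallinity of the homogenized energy density of periodic lattice systems. {\em Multiscale Model. Simul.} {\bf 21}.

\bibitem{CS} {\sc Coulhon, T. and Saloff-Coste, L.} (1993). Isop\'erim\'etrie pour les groupes et les vari\'et\'es. {\em Rev. Mat. Iberoamericana} {\bf 9}, 293--314.

\bibitem{DS} {\sc Davis, E. and Sethuraman, S.} (2016). Consistency of modularity clustering on random geometric graphs. arXiv:1604.03993.

\bibitem{FMRS} {\sc Franceschi, V., Monti, R., Righini, A. and Sigalotti, M.} (2023). The isoperimetric problem for regular and crystalline norms in $\mathbb H^1$. {\em J. Geom. Anal.} {\bf 33}.

\bibitem{FSS} {\sc Franchi, B., Serapioni, R. and Serra Cassano, F.} (1996). Meyers--Serrin type theorems and relaxation of variational integrals depending on vector fields. {\em Houston J. Math.} {\bf 22}, 859--890.

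\bibitem{GS} {\sc Garc\'{\i}a Trillos, N. and Slep\v{c}ev, D.} (2016). Continuum limit of total variation on point clouds. {\em Arch. Ration. Mech. Anal.} {\bf 220}, 193--241.

\bibitem{GN} {\sc Garofalo, N. and Nhieu, D.-M.} (1996). Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces. {\em Comm. Pure Appl. Math.} {\bf 49}, 1081--1144.

\bibitem{Gr} {\sc Gromov, M.} (1981). Groups of polynomial growth and expanding maps. {\em Publ. Math. IH\'ES} {\bf 53}, 53--78.

\bibitem{Gu} {\sc Guivarc'h, Y.} (1973). Croissance polynomiale et p\'eriodes des fonctions harmoniques. {\em Bull. Soc. Math. France} {\bf 101}, 333--379.

\bibitem{LM} {\sc Leonardi, G. P. and Masnou, S.} (2005). On the isoperimetric problem in the Heisenberg group $\mathbb H^n$. {\em Ann. Mat. Pura Appl.} {\bf 184}, 533--553.

\bibitem{LR} {\sc Leonardi, G. P. and Rigot, S.} (2003). Isoperimetric sets on Carnot groups. {\em Houston J. Math.} {\bf 29}, 609--637.

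\bibitem{Li} {\sc Lions, P.-L.} (1984). The concentration-compactness principle in the calculus of variations. The locally compact case, part 1. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 1}, 109--145.

\bibitem{Mo00} {\sc Monti, R.} (2000). Some properties of Carnot--Carath\'eodory balls in the Heisenberg group. {\em Rend. Lincei Mat. Appl.} {\bf 11}, 155--167.

\bibitem{Mo03} {\sc Monti, R.} (2003). Brunn--Minkowski and isoperimetric inequality in the Heisenberg group. {\em Ann. Acad. Sci. Fenn. Math.} {\bf 28}, 99--109.

\bibitem{Pa83} {\sc Pansu, P.} (1983). Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es. {\em Ergodic Theory Dynam. Systems} {\bf 3}, 415--445.

\bibitem{Pa89} {\sc Pansu, P.} (1989). M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un. {\em Ann. of Math.} {\bf 129}, 1--60.

\bibitem{Pa99} {\sc Pansu, P.} (1999). Profil isop\'erim\'etrique, m\'etriques p\'eriodiques et formes d'\'equilibre des cristaux. {\em ESAIM Control Optim. Calc. Var.} {\bf 4}, 631--665.

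\bibitem{Po} {\sc Pozuelo, J.} (2021). Existence of isoperimetric regions in sub-Finsler nilpotent groups. arXiv preprint.

\bibitem{PR} {\sc Pozuelo, J. and Ritor\'e, M.} (2023). Pansu--Wulff shapes in $\mathbb H^1$. {\em Adv. Calc. Var.} {\bf 16}, 69--98.

\bibitem{Ru} {\sc Ruzsa, I. Z.} (1995). Sets of sums and commutative graphs. {\em Studia Sci. Math. Hungar.} {\bf 30}, 127--148.

\bibitem{Tr} {\sc Trofimov, V. I.} (1985). Graphs with polynomial growth. {\em Math. USSR-Sb.} {\bf 51}, 405--417.

\end{thebibliography}

\end{document}
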